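\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\Gr}{\mathcal G}
\newcommand{\Nuc}{\mathcal N}
\newcommand{\Cst}{\mathrm C^*}
\newcommand{\Cred}{\mathrm C^*_{\mathrm r}}
\newcommand{\Add}{\mathsf{add}}
\newcommand{\Nand}{\mathsf{nand}}
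\newcommand{\Zero}{\mathsf{zero}}
\newcommand{\Skip}{\mathsf{skip}}
\newcommand{\defeq}{\mathrel{\vcentcolon=}}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}

\begin{document}
\title[Undecidable properties of automaton groups]{Contraction,
  Hausdorffness and simplicity are undecidable for automaton groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{automaton group; contracting group; groupoid of germs;
  singular point; Nekrashevych algebra; undecidability}
\subjclass[2020]{20F10; 20E08, 22A22, 46L55}

\begin{abstract}
  A finite invertible automaton generates a self-similar group, which
  in turn defines an \'etale groupoid.  We prove that no algorithm
  decides whether this group is contracting, confirming an expectation
  of Bartholdi and Mitrofanov.  It is also undecidable whether the
  group has singular points and whether the groupoid is Hausdorff.
  These three results follow from one inseparability theorem for
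  automata over two letters.  In addition, we prove that simplicity is
  undecidable for the Nekrashevych algebra over any field and for the
  reduced groupoid \(\Cst\)-algebra.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

We prove that no algorithm decides whether the group generated by a
finite automaton is contracting.  The same construction shows that no
algorithm decides whether this group has singular points, or whether
its groupoid of germs is Hausdorff.  All this holds already for the
alphabet with two letters.  A second construction shows that the
simplicity of the associated algebras is undecidable as well.

Let \(G\) be the group generated by a finite invertible automaton over
an alphabet~\(X\).  It acts on the tree~\(X^*\) of finite words, and
the action of \(g\in G\) below a vertex~\(v\) is described by another
element~\(g|_v\) of~\(G\).  The group is \emph{contracting} if a single
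finite set contains~\(g|_v\) for each \(g\in G\) and all sufficiently
long~\(v\).  This is the standing hypothesis in the theory of limit
spaces (see~\cite{Nekrashevych:Book}).  Whether or not it holds, \(G\)
and the prefix replacements generate an \'etale groupoid~\(\Gr(G)\) on
the space of infinite words (see~\cite{Nekrashevych:Cstar}).  This
groupoid is minimal and effective.  It may fail to be Hausdorff, and
then its algebras may fail to be simple (see~\cite{CEPSS}).

For contracting groups, these questions are settled by algorithms.
Steinberg and Szak\'acs~\cite{Steinberg-Szakacs} decide whether
\(\Gr(G)\) is Hausdorff and whether its Steinberg algebra, the
\emph{Nekrashevych algebra} of~\(G\), is simple.  Gardella,
Nekrashevych, Steinberg and Vdovina~\cite{GNSV} treat the
\(\Cst\)-algebra.  There is also a well known search that stops if and
only if a given automaton group is contracting.  Bartholdi and
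Mitrofanov expected that contraction is nevertheless undecidable (see
\cite[Section~4]{Bartholdi-Mitrofanov}, and compare~\cite{Bartholdi}).
Undecidability is known for the conjugacy problem~\cite{Sunic-Ventura}
and the order problem \cite{Gillibert:Order,Bartholdi-Mitrofanov} in
automaton groups, and for the finiteness~\cite{Gillibert:Finiteness}
and freeness~\cite{DRW} of automaton semigroups.  The results on
groups concern given elements, whereas contraction and Hausdorffness
require control over all elements at once.

The natural source of undecidability here is tilings.  D'Angeli,
Godin, Klimann, Picantin and Rodaro~\cite{DGKPR} relate the singular
points of an automaton group to periodic tilings by Wang tiles.  Two
difficulties arise.  First, the automaton must be invertible, which
forces the tiles to be deterministic from two adjacent corners.
Tilings and cellular automata with constraints of this kind are
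studied in \cite{Kari-Papasoglu,Lukkarila,Delacourt-Ollinger}.
Secondly, the inverses of the states add mirror images of the tiles,
and these may create periodic tilings that have nothing to do with the
encoded computation.

We deal with both difficulties through a class of partial maps on
binary sequences, which we call triangular programs.  Each instruction
in such a program changes or tests bits, depending only on earlier bits
that it leaves unchanged.  We prove that the programs that always get
stuck cannot be separated by an algorithm from those with a periodic
point.  This is an analogue of the theorem of Gurevich and
Koryakov~\cite{Gurevich-Koryakov} for general tilings.  The proof uses
the self-simulation method of G\'acs~\cite{Gacs} and of Durand,
Romashchenko and Shen~\cite{DRS}, together with Bennett's way of
erasing intermediate results~\cite{Bennett}.  A reversible form of
self-simulation appears in~\cite{Zinoviadis}.  What we add is a form
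in which information travels in the same single direction, both
forwards and backwards in time.  In the resulting automaton, a state
next to the inverse of a state must cancel or die.  This gives the
required control over all group elements and leads to
Theorem~\ref{the:main}.

The result on simplicity, Theorem~\ref{the:simple}, is independent of
this and uses a fixed alphabet with 22 letters.
Like~\cite{Sunic-Ventura}, it relies on Mihailova's subgroups of a
product of free groups~\cite{Mihailova} and on the automata for
integer matrices of Brunner and Sidki~\cite{Brunner-Sidki}.  It
concerns the Nekrashevych algebra and the reduced \(\Cst\)-algebra.
We do not settle the corresponding question for the full
\(\Cst\)-algebra.

\section{Automaton groups and their groupoids}
\label{sec:groups}

We refer to~\cite{Nekrashevych:Book} for background and only fix our
notation.  Let \(X\) be a finite set with at least two elements.
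Write \(X^*\) and~\(X^\omega\) for the sets of finite and right
infinite words.  An \emph{automaton} over~\(X\) is a finite set of
states, where each state~\(s\) comes with a permutation
\(\xi\mapsto s(\xi)\) of~\(X\) and with states~\(s|_\xi\) for
\(\xi\in X\).  Thus all our automata are invertible.  The recursion
\[
  s(\xi x) = s(\xi)\, s|_\xi(x)
\]
lets the states act on \(X^*\) and~\(X^\omega\).  The states visited
while \(s\) reads~\(x\) form the \emph{run} of~\(s\) with input~\(x\)
and output~\(s(x)\).

Let \(G\) be the group of homeomorphisms of~\(X^\omega\) generated by
the states.  For \(g\in G\) and \(v\in X^*\), there is a unique
\emph{section} \(g|_v\in G\) with \(g(vx)=g(v)\,g|_v(x)\) for all
\(x\in X^\omega\).  It satisfies
\begin{equation}
  \label{eq:sections}
  (gh)|_v = g|_{h(v)}\,h|_v,\qquad
  (g^{-1})|_{g(v)} = (g|_v)^{-1},\qquad
  g|_{uv} = (g|_u)|_v.
\end{equation}
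The element~\(g\) is the identity on the cylinder~\(vX^\omega\) if and
only if \(g(v)=v\) and \(g|_v=1\).

\begin{definition}
  \label{def:contracting}
  The group~\(G\) is \emph{contracting} if there is a finite subset
  \(\Nuc\subseteq G\) such that, for each \(g\in G\), we have
  \(g|_v\in\Nuc\) for all sufficiently long~\(v\).  The smallest such
  set is the \emph{nucleus}.  A point \(x\in X^\omega\) is
  \emph{singular} if some \(g\in G\) fixes~\(x\), but is not the
  identity on any neighbourhood of~\(x\).
\end{definition}

\begin{example}
  \label{exa:adding}
  Let \(X=\{0,1\}\).  The \emph{adding machine} has a trivial
  state~\(e\), which fixes both letters and is its own section, and a
  state~\(t\) with
  \[
    t(0)=1,\qquad t|_0=e,\qquad t(1)=0,\qquad t|_1=t.
  \]
  Then \(t\) adds~\(1\) to a \(2\)-adic integer.  So it has infinite
  order and no fixed points.  The only infinite run of~\(t\) that
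  avoids~\(e\) has input~\(1^\omega\) and output~\(0^\omega\).
\end{example}

For \(u,v\in X^*\) and \(g\in G\), let \(\Theta(u,g,v)\) be the set of
germs of the homeomorphism
\[
  vX^\omega\to uX^\omega,\qquad vx\mapsto u\,g(x).
\]
All these germs form a second countable \'etale groupoid~\(\Gr(G)\)
with unit space~\(X^\omega\).  The sets \(\Theta(u,g,v)\) are compact
open bisections and form a basis of its topology.  We call them
\emph{basic slices}.  The groupoid is effective because it consists of
germs, and it is minimal because the orbit of~\(x\) contains \(ux\)
for all \(u\in X^*\).

\begin{lemma}
  \label{lem:Hausdorff}
  If \(\Theta(u,g,v)\) contains a unit, then \(u=v\).  The
  groupoid~\(\Gr(G)\) fails to be Hausdorff if and only if there are
  \(g\in G\) and \(x\in X^\omega\) such that \(g\) is not the identity
  near~\(x\), but each neighbourhood of~\(x\) contains a nonempty open
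  set on which \(g\) is the identity.  Such a point~\(x\) is singular.
\end{lemma}

\begin{proof}
  If \(\Theta(u,g,v)\) contains a unit, then its homeomorphism is the
  identity on some cylinder \(vwX^\omega\).  The image of this cylinder
  is \(u\,g(w)X^\omega\).  So \(vw=u\,g(w)\).  This gives \(u=v\)
  because \(w\) and~\(g(w)\) have the same length.

  An \'etale groupoid with Hausdorff unit space is Hausdorff if and
  only if the unit space is closed.  By the first statement, an arrow
  in the closure of the unit space belongs to some \(\Theta(u,g,u)\).
  Let \(ux\) be its source.  The condition on \(g\) and~\(x\) in the
  lemma says precisely that this arrow is a limit of units without
  being a unit.  It implies \(g(x)=x\) by continuity.
\end{proof}

\section{Triangular programs}
\label{sec:programs}

In this section, we introduce the dynamical systems that our automata
will encode.  Then we describe two operations on them.  The first
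replaces complicated instructions by many simple ones.  The second
replaces a very long list of simple instructions by a short list.

Let \(k\ge2\).  An \emph{instruction} of period~\(k\) consists of a
\emph{type}, which is either ``flip'' or ``test'', a \emph{phase}
\(i\in\{0,\dotsc,k-1\}\), and a function
\(\varphi\colon\F_2^{k-1}\to\F_2\).  For \(z\in\F_2^\Z\) and
\(m\in\Z\), let
\[
  \varphi[z,m]\defeq\varphi(z_{m-k+1},\dotsc,z_{m-1}).
\]
A flip acts on~\(\F_2^\Z\) by adding \(\varphi[z,m]\) to~\(z_m\) for
all \(m\equiv i\bmod k\).  It changes none of the bits that it reads,
and so it is an involution.  A test acts as the identity map on the
set of those~\(z\) with \(\varphi[z,m]=0\) for all
\(m\equiv i\bmod k\), and it is undefined elsewhere.

\begin{definition}
  \label{def:program}
  A (triangular) \emph{program} of period~\(k\) is a nonempty finite
  list~\(P\) of instructions of period~\(k\).  Executing them in order
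  gives a partial map on~\(\F_2^\Z\), which we also denote by~\(P\).
  We call~\(P\) \emph{mortal} if some power of~\(P\) has empty domain.
  We call~\(P\) \emph{cyclic} if there are \(N\ge1\) and a periodic
  sequence \(z\in\F_2^\Z\) with \(P^N(z)=z\).
\end{definition}

A program cannot be both mortal and cyclic.

\begin{example}
  \label{exa:counter}
  Reserve \(\ell\le k\) consecutive bits in each period for an element
  of \(\Z/2^\ell\), with the least significant digit first.  For
  \(b=\ell-1,\dotsc,0\), in this order, change digit number~\(b\) if
  the digits with numbers \(0,\dotsc,b-1\) are all~\(1\).  These
  \(\ell\) flips add~\(1\) to each of the stored numbers.  They form a
  cyclic program.  If \(\ell<k\) and we append a test that forbids the
  number~\(0\), then the program becomes mortal.
\end{example}

We call the following instructions of period \(Q\ge3\)
\emph{elementary}.  Here \(p\in\Z/Q\), and the formulas apply to all
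\(m\equiv p\bmod Q\):
\begin{itemize}
\item \(\Add(p)\) adds \(z_{m-1}\) to~\(z_m\);
\item \(\Nand(p)\) adds \(1+z_{m-1}z_{m-2}\) to~\(z_m\);
\item \(\Zero(p)\) tests that \(z_m=0\);
\item \(\Skip\) does nothing.
\end{itemize}
A program is \emph{elementary} if all its instructions are.

A \emph{circuit} with \(N\) gates is a list of \(N\) NAND gates, where
each of the two inputs of a gate is a variable or an earlier gate.  It
computes the value of its last gate.

\begin{lemma}
  \label{lem:compile}
  Let \(P\) be a program of period~\(k\) with \(L\) instructions, whose
  functions are given by circuits with \(N\) gates each.  There is an
  elementary program~\(E\) of period \(Q\defeq k(3N+1)\) and length
  \[
    Q+L\bigl(2N(8Q+1)+1\bigr)
  \]
  that is mortal if \(P\) is mortal and cyclic if \(P\) is cyclic.  The
  instruction of~\(E\) with a given number may be found by a bounded
  number of arithmetic operations and comparisons, by looking up the
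  type and phase of one instruction of~\(P\), and by looking up the
  inputs of one gate.
\end{lemma}

\begin{proof}
  We first explain how to add distant bits.  For \(c<d<c+Q\), let
  \(S(c,d)\) be the list
  \[
    \Add(c+1),\dotsc,\Add(d-1),\Add(d),\Add(d-1),\dotsc,\Add(c+1),
  \]
  and let \(S(d,d)\) be empty.  The first half of \(S(c,d)\) forms
  partial sums, and the second half undoes this, except at
  position~\(d\).  So \(S(c,d)\) adds \(z_c+\dotsb+z_{d-1}\)
  to~\(z_d\).  Hence \(S(c,d)\) followed by \(S(c+1,d)\) adds \(z_c\)
  to~\(z_d\), does the same in all translates by~\(Q\Z\), and changes
  nothing else.  Pad this list with \(\Skip\) to length~\(4Q\) and call
  it \(T(c,d)\).

  Let \(s\defeq3N+1\).  Define \(\iota\colon\F_2^\Z\to\F_2^\Z\) by
  putting \(z_m\) at position~\(ms\) and zeros everywhere else.  The
  program~\(E\) starts with one instruction for each
  \(p=0,\dotsc,Q-1\), namely, \(\Skip\) if \(s\) divides~\(p\) and
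  \(\Zero(p)\) otherwise.  So the domain of~\(E\) is contained in the
  image of~\(\iota\).

  Then \(E\) continues with one segment for each instruction of~\(P\).
  Let the instruction have phase~\(i\) and function~\(\varphi\).  We
  only use positions in the interval
  \[
    J\defeq\{(i-k+1)s,\dotsc,is\}.
  \]
  It has at most \(Q\) elements.  So its translates by~\(Q\Z\) are
  disjoint, and it suffices to describe what happens in~\(J\).  The
  variables of~\(\varphi\) are stored at
  \((i-k+1)s,\dotsc,(i-1)s\).  We store the value of gate number~\(g\)
  at \(d_g\defeq(i-1)s+3g\).  Its inputs are stored at positions
  \(c_g,c'_g<d_g-2\).  For \(g=1,\dotsc,N\), execute
  \[
    T(c_g,d_g-2),\qquad T(c'_g,d_g-1),\qquad \Nand(d_g).
  \]
  This is a list~\(R\) of \(N(8Q+1)\) involutions, which neither read
  nor change position~\(is\).  When applied to~\(\iota(z)\), it leaves
  the variables intact and puts \(\varphi[z,i]\) at \(d_N=is-1\).  The
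  segment consists of~\(R\), then \(\Add(is)\) for a flip or
  \(\Zero(is-1)\) for a test, and then \(R\) in reverse order.  The
  last part restores the zeros.  So \(\iota\) intertwines the
  instruction with its segment, including the domains.

  Thus \(E\circ\iota=\iota\circ P\) as partial maps.  Since the domain
  of~\(E\) lies in the image of~\(\iota\), mortality passes from \(P\)
  to~\(E\).  So does cyclicity because \(\iota\) maps periodic
  sequences to periodic sequences.  All segments have the same length,
  and so do the parts for the gates and the lists \(T(c,d)\).
  Therefore, division with remainder locates an instruction with a
  given number.
\end{proof}

Now let \(E=(E_0,\dotsc,E_{2^\ell-1})\) be an elementary program of
period~\(Q\) with \(3\le Q\le2^\ell\).  Shorter programs are padded
with \(\Skip\).  We are going to define a program \(C_\ell(E)\) of
period \(3(2\ell+1)\).  Cut a binary sequence into \emph{cells} of
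\(2\ell+1\) bits.  Cell number \(\nu\in\Z\) consists of an
\emph{address}~\(\alpha_\nu\) with \(\ell\) bits, a
\emph{time}~\(\tau_\nu\) with \(\ell\) bits, and a \emph{data
bit}~\(d_\nu\), in this order.  The program has three stages:
\begin{enumerate}
\item Test that \(\alpha_\nu<Q\), that
  \(\alpha_\nu\equiv\alpha_{\nu-1}+1\bmod Q\), that
  \(\tau_\nu=\tau_{\nu-1}\), and that \(d_\nu=0\) in case
  \(E_{\tau_\nu}=\Zero(\alpha_\nu)\).
\item Add \(d_{\nu-1}\) to~\(d_\nu\) if
  \(E_{\tau_\nu}=\Add(\alpha_\nu)\), and add \(1+d_{\nu-1}d_{\nu-2}\)
  to~\(d_\nu\) if \(E_{\tau_\nu}=\Nand(\alpha_\nu)\).
\item Add \(1\) to~\(\tau_\nu\) modulo~\(2^\ell\) as in
  Example~\ref{exa:counter}.
\end{enumerate}
Each stage is carried out for \(\nu\equiv0,1,2\bmod3\) before the next
stage begins.  The test for cell~\(\nu\) is placed at the first bit of
cell \(\nu+1\).  Then every instruction only reads earlier bits at
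distance at most \(2(2\ell+1)\).  So \(C_\ell(E)\) is a program with
\(3\ell+6\) instructions.  Their types and phases depend only
on~\(\ell\), and the first one is a test.

\begin{lemma}
  \label{lem:clock}
  If \(E\) is mortal, then so is \(C_\ell(E)\).  If \(E\) is cyclic,
  then so is \(C_\ell(E)\).
\end{lemma}

\begin{proof}
  Let \(C\defeq C_\ell(E)\).  In a sequence in the domain of~\(C\), all
  cells have the same time~\(\tau\), and
  \(\alpha_\nu\equiv\nu+a\bmod Q\) for some \(a\in\Z\).  The addresses
  never change.  Let \(z_{\nu+a}\defeq d_\nu\).  The cells that are
  active in the second stage have distance at least \(Q\ge3\), so that
  none of them reads the data bit of another one.  Hence \(C\) applies
  \(E_\tau\) to~\(z\) and replaces \(\tau\) by \(\tau+1\).  On a
  sequence with such addresses and times, \(C\) is defined if and only
  if \(E_\tau(z)\) is.

  The time reaches~\(0\) after fewer than \(2^\ell\) applications
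  of~\(C\).  From then on, \(C^{2^\ell}\) applies \(E\) to the data.
  So if \(E^N\) has empty domain, then so has \(C^{(N+1)2^\ell}\).  If
  \(z\) is periodic and \(E^N(z)=z\), then the cells
  \((\nu\bmod Q,0,z_\nu)\) form a periodic sequence that is fixed
  by~\(C^{N2^\ell}\).
\end{proof}

\section{Self-simulating programs}
\label{sec:self-simulation}

We are going to build programs~\(P_n\) such that \(P_n\) is obtained
from~\(P_{n+1}\) by the two operations above, until a given Turing
machine halts.  This is possible because \(P_n\) only has to look up
single gates in the circuits for~\(P_{n+1}\), which takes much less
time than evaluating these circuits.

Our Turing machines have one tape and read binary input.  We identify
a machine~\(A\) with a binary string that lists its transition table,
and write \(\abs{A}\) for the length of this string.  Tuples are
encoded in a fixed standard way, with the parameter~\(n\) below written
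in unary.  We need the following standard fact (see
\cite[Sections 8.2 and~20.1]{Papadimitriou}).

\begin{lemma}
  \label{lem:circuits}
  Fix a polynomial~\(f\).  There is a constant~\(c\) with the following
  property.  Let \(n\ge1\), let \(A\) be a machine with
  \(\abs{A}\le n\), let \(y\) be a binary string and let \(m\ge1\) with
  \(\abs{y}+m\le f(n)\).  There is a circuit with \(2^{cn}\) gates whose
  value at \(w\in\F_2^m\) is~\(1\) if and only if \(A\) accepts~\(yw\)
  within \(2^n\) steps.  The inputs of a gate can be computed from its
  number and from \(A,y,m,n\) in time polynomial in~\(n\).
\end{lemma}

\begin{proof}
  The computation table of~\(A\) has \(2^{O(n)}\) entries.  Each
  records a tape symbol and possibly a state, using \(O(n)\) bits.  Its
  first row consists of constants and the variables~\(w\).  Any other
  entry is computed from at most three entries in the previous row by
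  a circuit of size polynomial in~\(n\), which is read off from~\(A\).
  Acceptance is a disjunction over the last row.  Number the gates row
  by row and entry by entry, and put unused gates in front to reach
  the number~\(2^{cn}\).  Then the number of a gate determines, by
  division with remainder, the entry to which it belongs and its place
  in the small circuit for that entry.
\end{proof}

\begin{proposition}
  \label{pro:programs}
  There is an algorithm that turns a Turing machine~\(M\) into a
  program \(P(M)\) with the following properties:
  \begin{enumerate}
  \item if \(M\) halts on the empty input with output~\(0\), then
    \(P(M)\) is mortal;
  \item if \(M\) halts on the empty input with output~\(1\), then
    \(P(M)\) is cyclic.
  \end{enumerate}
\end{proposition}

\begin{proof}
  We say that a program has \emph{shape~\(n\)} if it has the same
  period, length, types and phases as the programs \(C_{n^2}(E)\).  Such
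  a program is specified by \(3n^2+6\) arbitrary functions~\(\varphi_j\)
  of \(6n^2+2\) bits.

  Let \(A\) and~\(M\) be machines with \(\abs{A}+\abs{M}\le n\).  Define
  a program \(P'(A,M,n)\) of shape \(n+1\) by
  \begin{equation}
    \label{eq:next_level}
    \varphi_j(w)=1 \iff
    A \text{ accepts } (A,M,n+1,j,w) \text{ within } 2^n \text{ steps}.
  \end{equation}
  Lemma~\ref{lem:circuits} gives circuits with \(2^{cn}\) gates for
  these functions, where \(c\) depends neither on \(A\) nor on~\(M\).
  Let \(E(A,M,n)\) be the elementary program that
  Lemma~\ref{lem:compile} produces from them.  Its period and length are
  \(2^{O(n)}\).  So there is a constant~\(n_1\), independent of \(A\)
  and~\(M\), such that both are at most~\(2^{n^2}\) for \(n\ge n_1\).
  For these~\(n\), we get a program
  \[
    C(A,M,n)\defeq C_{n^2}\bigl(E(A,M,n)\bigr)
  \]
  of shape~\(n\).  By Lemmas \ref{lem:compile} and~\ref{lem:clock}, it
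  is mortal or cyclic whenever \(P'(A,M,n)\) is.  To evaluate one of its
  functions, we need arithmetic with numbers of \(O(n^2)\) digits and a
  single instruction of \(E(A,M,n)\).  By Lemmas \ref{lem:compile}
  and~\ref{lem:circuits}, this takes time polynomial in~\(n\), uniformly
  in \(A\) and~\(M\).

  Let \(A_0\) be a machine that treats an input \((A,M,n,j,w)\) with
  \(n\ge n_1\) and \(n\ge\abs{A}+\abs{M}\) as follows.  It runs~\(M\) on
  the empty input for \(n\) steps.  If \(M\) has halted with
  output~\(0\), then \(A_0\) accepts.  If \(M\) has halted with
  output~\(1\), then \(A_0\) rejects.  Otherwise, \(A_0\) accepts if and
  only if the \(j\)th function of \(C(A,M,n)\) has the value~\(1\)
  at~\(w\).  This definition does not refer to~\(A_0\) itself, and
  \(A_0\) never runs~\(A\).  Its running time on these inputs is bounded
  by a polynomial~\(p(n)\).  Choose \(n_2\ge n_1\) with
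  \(p(n+1)\le2^n\) for all \(n\ge n_2\).

  Given~\(M\), let \(n_0\defeq\max\{n_2,\abs{A_0}+\abs{M}\}\).  For
  \(n\ge n_0\), let \(P_n\) be the program of shape~\(n\) with
  \[
    \varphi_j(w)=1 \iff A_0 \text{ accepts } (A_0,M,n,j,w).
  \]
  We put \(P(M)\defeq P_{n_0}\).  The tables of its functions are
  computable from~\(M\).  The choice of~\(n_2\) makes the time limit
  in~\eqref{eq:next_level} irrelevant for \(A=A_0\).  Therefore,
  \[
    P'(A_0,M,n)=P_{n+1}\qquad\text{for all }n\ge n_0.
  \]

  Assume that \(M\) halts with output \(0\) or~\(1\).  Let \(m\ge n_0\)
  be minimal such that this happens within \(m\) steps.  If the output
  is~\(0\), then all functions of~\(P_m\) are constant~\(1\).  Its first
  test always fails, and so \(P_m\) is mortal.  If the output is~\(1\),
  then all functions of~\(P_m\) vanish.  Then \(P_m\) acts as the
  identity map and is cyclic.  For \(n_0\le n<m\), we have
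  \(P_n=C(A_0,M,n)\), which inherits either property from~\(P_{n+1}\).
  A downward induction on~\(n\) proves the claim for~\(P_{n_0}\).
\end{proof}

\section{The automaton of a program}
\label{sec:automaton}

In this section, we turn a program into an automaton over \(\{0,1\}\)
and read off properties of its group from the program.  Let
\(P=(I_0,\dotsc,I_{L-1})\) have period~\(k\).  After appending flips
with the zero function, we may assume that \(L\) is a power of~\(2\).
We index the instructions by \(j\in\Z/L\).  Let \(I_j\) have
phase~\(i_j\) and function~\(\varphi_j\).

Cut \(z\in\F_2^\Z\) into the \emph{blocks}
\((z_{\nu k},\dotsc,z_{\nu k+k-1})\) for \(\nu\in\Z\).  For a
block~\(b\), let \(b^{<j}\) and~\(b^{>j}\) be the words formed by its
bits before and after position~\(i_j\), respectively.  If \(b\) is
preceded by the block~\(b'\), then \(I_j\) acts on~\(b\) through the
value of~\(\varphi_j\) at the word \((b')^{>j}\,b^{<j}\).

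A \emph{symbol} is an element of \(\Sigma\defeq\Z/L\times\F_2^k\).  We
write it as a word \(\sigma_1\dotsm\sigma_h\) of \(h\) bits, starting
with the digits of the first entry, least significant digit first.  A
\emph{context} is a pair \(q=(j,a)\) with \(j\in\Z/L\) and
\(a\in\F_2^{k-1-i_j}\).  It defines a permutation of~\(\Sigma\) by
\[
  \pi_q(j',b)\defeq(j'+1,\tilde b),
\]
where \(\tilde b=b\) if \(I_j\) is a test, and \(\tilde b\) is \(b\)
with \(\varphi_j(a\,b^{<j})\) added at position~\(i_j\) if \(I_j\) is a
flip.  This permutation is triangular, that is, it adds to each bit a
function of the earlier bits.  We say that \(q\) \emph{accepts} the
symbol \(\sigma=(j',b)\) if \(j'=j\) and if, in case \(I_j\) is a test,
\(\varphi_j(a\,b^{<j})=0\).  Then we define the next context
\[
  q\cdot\sigma\defeq(j,b^{>j}).
\]
The following observation is the reason for our definition of a
program.

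\begin{lemma}
  \label{lem:reset}
  Let \(q\) accept~\(\sigma\) and let \(q'\) accept~\(\sigma'\).  If
  \(\sigma=\sigma'\) or \(\pi_q(\sigma)=\pi_{q'}(\sigma')\), then
  \(q\cdot\sigma=q'\cdot\sigma'\).
\end{lemma}

\begin{proof}
  The context \((j,b^{>j})\) is determined by \(\sigma=(j,b)\).  It is
  also determined by \(\pi_q(\sigma)=(j+1,\tilde b)\) because
  \(\tilde b^{>j}=b^{>j}\).
\end{proof}

The \emph{code word} of a symbol is
\[
  c(\sigma)\defeq 110\,\sigma_10\,\sigma_20\dotsm\sigma_h0.
\]
In a concatenation of code words, the factor~\(11\) occurs exactly at
the beginnings of the code words.

\begin{definition}
  \label{def:automaton}
  The \emph{automaton of~\(P\)} has the alphabet \(\{0,1\}\).  Its
  states are the states \(e\) and~\(t\) of Example~\ref{exa:adding} and
  the pairs \([q,p]\), where \(q\) is a context and \(p\) is a proper
  prefix of a code word.  We write \([q]\) if \(p\) is empty.  The state
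  \([q,p]\) treats a letter~\(\xi\) as follows.
  \begin{enumerate}
  \item Suppose that \(p\xi\) is not a prefix of a code word.  Then the
    output is~\(\xi\).  The next state is~\(t\) if \(p\xi=10\), and
    \(e\) otherwise.
  \item Suppose that \(p\xi\) is a prefix of \(c(\sigma)\).  Then the
    output is letter number \(\abs{p}+1\) of \(c(\pi_q(\sigma))\).  The
    next state is \([q,p\xi]\) if \(p\xi\neq c(\sigma)\).  If
    \(p\xi=c(\sigma)\), then it is \([q\cdot\sigma]\) if \(q\)
    accepts~\(\sigma\), and \(e\) otherwise.
  \end{enumerate}
  Let \(G_P\) be the group generated by this automaton.
\end{definition}

Since \(\pi_q\) is triangular, the output in the second case depends
only on \(q\) and~\(p\xi\), and each state permutes the two letters.  A
state~\([q]\) maps \(c(\sigma)\) to \(c(\pi_q(\sigma))\).  It fixes the
words \(0\) and~\(10\), with the sections \(e\) and~\(t\), respectively.

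Let \(F\) be the free group on the states other than~\(e\), and
identify \(e\) with its unit.  It acts on words through~\(G_P\).  The
formulas~\eqref{eq:sections} define sections \(W|_v\in F\) for
\(W\in F\).  Explicitly, let
\(W=s_N^{\varepsilon_N}\dotsm s_1^{\varepsilon_1}\) be reduced, let
\(x\in\{0,1\}^\omega\), and put
\begin{equation}
  \label{eq:intermediate}
  x_0\defeq x,\qquad x_i\defeq s_i^{\varepsilon_i}(x_{i-1}).
\end{equation}
The \(i\)th run is the run of~\(s_i\) with input~\(x_{i-1}\) and
output~\(x_i\) if \(\varepsilon_i=1\), and with input~\(x_i\) and
output~\(x_{i-1}\) if \(\varepsilon_i=-1\).  For a prefix~\(v\) of~\(x\),
we get \(W|_v\) by advancing all runs by \(\abs{v}\) steps and reducing
the resulting word.  So the length of the sections along~\(x\) never
increases.

We say that \(W\) \emph{survives}~\(x\) if all its sections along~\(x\)
have the same length as~\(W\).  Then no run reaches~\(e\) and no
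cancellation occurs.  In this case, \(W^{-1}\) survives~\(W(x)\), and
\(W|_v\) survives~\(x'\) whenever \(x=vx'\).

\begin{lemma}
  \label{lem:survive}
  Let \(W\neq1\) survive~\(x\).  Then some section of~\(W\) along~\(x\)
  is equal to~\(t^{\pm1}\) or to \(([q_N]\dotsm[q_1])^{\pm1}\) for
  contexts \(q_1,\dotsc,q_N\).
\end{lemma}

\begin{proof}
  A run that reaches~\(t\) stays there because it avoids~\(e\).  After
  passing to a section, we may assume that each run is either constantly
  equal to~\(t\) or never meets~\(t\).  A run of the first kind has
  constant input and output.  For a run of the second kind, the input and
  the output consist of a suffix of a code word followed by code words.
  So they are not constant, and the run is in a state of the form~\([q]\)
  exactly when a factor~\(11\) begins in its input or, equivalently, in
  its output.

  The runs with numbers \(i\) and \(i+1\) share the sequence~\(x_i\)
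  in~\eqref{eq:intermediate}.  Hence all runs are of the same kind.  If
  they are of the first kind, then \(W=t^{\pm N}\).  Here \(N\ge2\) is
  impossible because \(x_1\) would have to be both \(0^\omega\)
  and~\(1^\omega\).

  If they are of the second kind, then they reach states of the
  form~\([q]\) at the same times.  So we may pass to a section and assume
  \(s_i=[q_i]\) for all~\(i\).  Suppose that
  \(\varepsilon_i\neq\varepsilon_{i+1}\).  Then \(x_i\) is the input of
  both adjacent runs or the output of both.  Both runs accept their
  first symbol because they avoid~\(e\).  By Lemma~\ref{lem:reset}, they
  are in the same state after one code word.  This causes a
  cancellation, which contradicts survival.  So all exponents are equal.
\end{proof}

\begin{lemma}
  \label{lem:orbit}
  Let \(W=[q_N]\dotsm[q_1]\) with \(N\ge1\) survive~\(x\).  Then there are
  \(j\in\Z/L\) and periodic sequences \(z^0,\dotsc,z^N\in\F_2^\Z\) with
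  \[
    z^{i+1}=I_{j+i}(z^i)\qquad\text{for } 0\le i<N.
  \]
  If, in addition, \(W(x)=x\), then \(P\) is cyclic.
\end{lemma}

\begin{proof}
  No run of~\(W\) reaches~\(t\), unless \(N=1\).  Indeed, all runs start
  their code words at the same times.  If one of them is the first to
  read~\(10\) at such a time, then all of them do, because they leave
  this word unchanged.  The section then becomes~\(t^N\), which survives
  no sequence if \(N\ge2\).  In the remaining case \(N=1\), we apply the
  lemma only to runs that avoid~\(t\), as provided by the proof of
  Lemma~\ref{lem:survive}, and we take this as part of the hypothesis.

  So each sequence in~\eqref{eq:intermediate} has the form
  \(x_i=c(\sigma_{i,0})\,c(\sigma_{i,1})\dotsm\), and all symbols read by
  the runs are accepted.  Let \(j\) be the first entry of~\(q_1\).  A run
  keeps the first entry of its context.  It only accepts symbols with
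  this first entry, which it increases by~\(1\).  Therefore,
  \(\sigma_{i,\nu}=(j+i,b_{i,\nu})\) for some blocks~\(b_{i,\nu}\).  For
  \(i<N\) and \(\nu\ge1\), the symbol \(\sigma_{i,\nu}\) is read in the
  context \((j+i,b_{i,\nu-1}^{>j+i})\).  Thus the instruction~\(I_{j+i}\),
  applied to the block~\(b_{i,\nu}\) preceded by~\(b_{i,\nu-1}\), is
  defined and gives~\(b_{i+1,\nu}\).

  These conditions only involve two consecutive columns
  \((b_{i,\nu})_{0\le i\le N}\).  There are \(\nu<\nu'\) with the same
  column.  Repeating the columns with numbers \(\nu,\dotsc,\nu'-1\) in
  both directions gives the sequences~\(z^i\).

  If \(W(x)=x\), then \(\sigma_{N,\nu}=\sigma_{0,\nu}\) for all~\(\nu\).
  So \(L\) divides~\(N\) and \(z^N=z^0\).  Choose \(0\le i<N\) with
  \(j+i=0\) in~\(\Z/L\).  Then \(P^{N/L}(z^i)=z^i\).
\end{proof}

\begin{remark}
  \label{rem:length_one}
  For \(N=1\), Lemma~\ref{lem:orbit} is to be read with the extra
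  hypothesis stated in its proof, namely, that the run avoids~\(t\).  Its
  last assertion needs no such proviso: a run that reaches~\(t\) cannot
  have equal input and output.  Below we use the first assertion only for
  \(N\ge2\).
\end{remark}

\begin{proposition}
  \label{pro:mortal}
  If \(P\) is mortal, then \(G_P\) is contracting.
\end{proposition}

\begin{proof}
  Let \(P^m\) have empty domain and put \(N_0\defeq(m+1)L\ge2\).  Any
  \(N_0\) cyclically consecutive instructions contain \(m\) complete
  consecutive passes through~\(P\).  So Lemmas \ref{lem:survive}
  and~\ref{lem:orbit} show that a word \(W\in F\) of length at
  least~\(N_0\) survives no infinite sequence.  The finite words~\(v\) for
  which \(W|_v\) is as long as~\(W\) thus form a subtree of \(\{0,1\}^*\)
  without an infinite branch.  It is finite by K\H{o}nig's Lemma.  Hence
  all sufficiently deep sections of~\(W\) are shorter than~\(W\).  By
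  induction on the length, all sufficiently deep sections of any
  \(W\in F\) have length less than~\(N_0\).  There are only finitely many
  such words.
\end{proof}

\begin{proposition}
  \label{pro:cyclic}
  The following are equivalent:
  \begin{enumerate}
  \item \label{en:cyclic}%
    \(P\) is cyclic;
  \item \label{en:nonHausdorff}%
    \(\Gr(G_P)\) is not Hausdorff;
  \item \label{en:singular}%
    \(G_P\) has a singular point.
  \end{enumerate}
  If they hold, then \(G_P\) is not contracting.
\end{proposition}

\begin{proof}
  Lemma~\ref{lem:Hausdorff} shows that \ref{en:nonHausdorff}
  implies~\ref{en:singular}.

  Assume~\ref{en:singular}.  Then some \(W\in F\) fixes a point~\(x\) and
  has only nontrivial sections along~\(x\).  Their lengths are eventually
  constant.  So some nontrivial section survives and fixes the
  corresponding tail of~\(x\).  This remains true for further sections and
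  for their inverses.  Since \(t\) has no fixed points,
  Lemma~\ref{lem:survive} gives a word \([q_N]\dotsm[q_1]\) that survives
  and fixes some sequence.  Then \(P\) is cyclic by
  Lemma~\ref{lem:orbit}.

  Assume~\ref{en:cyclic}.  There are a positive multiple~\(N\) of~\(L\)
  and sequences \(z^0,\dotsc,z^N\) with \(z^{i+1}=I_i(z^i)\) and
  \(z^N=z^0\), such that \(z^0\) is periodic.  Choose a period of the
  form~\(pk\).  The instructions commute with the shift by~\(k\), and so
  all~\(z^i\) have this period.  Let \(b_{i,\nu}\) be the blocks of~\(z^i\)
  and put
  \[
    u_i\defeq c(i,b_{i,0})\dotsm c(i,b_{i,p-1}),\qquad
    q_i\defeq(i,b_{i,p-1}^{>i}),
  \]
  where the first entries are taken modulo~\(L\).  Since
  \(b_{i,-1}=b_{i,p-1}\), the state~\([q_i]\) maps \(u_i\) to~\(u_{i+1}\)
  and returns to itself.  Let \(u\defeq u_0=u_N\) and
  \(g\defeq[q_{N-1}]\dotsm[q_0]\in G_P\).  Then \(g\) fixes the words
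  \(u\), \(0\) and~\(10\), and
  \[
    g|_u=g,\qquad g|_0=1,\qquad g|_{10}=t^N.
  \]
  The last equation shows that \(g\) has infinite order.  Since
  \(g|_{u^n}=g\neq1\) for all~\(n\), it is not the identity
  near~\(u^\omega\).  But it is the identity on the cylinders of the
  words~\(u^n0\).  So \ref{en:nonHausdorff} holds by
  Lemma~\ref{lem:Hausdorff}.

  In addition, \((g^m)|_{u^n}=g^m\) for all \(m,n\ge1\).  So a
  set~\(\Nuc\) as in Definition~\ref{def:contracting} would contain all
  positive powers of~\(g\).  Hence \(G_P\) is not contracting.
\end{proof}

We now have all the ingredients for our main result.

\begin{theorem}
  \label{the:main}
  Consider the following two sets of automata over \(\{0,1\}\):
  \begin{enumerate}
  \item those that generate a contracting group without singular points;
  \item those that generate a group that is not contracting and whose
    groupoid is not Hausdorff.
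  \end{enumerate}
  No decidable set of automata contains the first set and is disjoint from
  the second.  In particular, for a group~\(G\) given by a finite automaton
  over \(\{0,1\}\), it is undecidable whether \(G\) is contracting, whether
  \(G\) has a singular point, and whether \(\Gr(G)\) is Hausdorff.
\end{theorem}

\begin{proof}
  The automaton of the program \(P(M)\) in
  Proposition~\ref{pro:programs} is computable from~\(M\).  If \(M\) halts
  with output~\(0\), then \(P(M)\) is mortal and hence not cyclic.  Then
  the automaton belongs to the first set by Propositions \ref{pro:mortal}
  and~\ref{pro:cyclic}.  If \(M\) halts with output~\(1\), then \(P(M)\) is
  cyclic, and the automaton belongs to the second set by
  Proposition~\ref{pro:cyclic}.  So a decidable set as in the statement
  would give a decidable set of machines that contains all machines with
  output~\(0\) and none with output~\(1\).  It is a classical fact that no
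  such set exists (see \cite[\S7.7]{Rogers}).

  Being contracting, having no singular points, and having a Hausdorff
  groupoid all hold on the first set and fail on the second, by
  Lemma~\ref{lem:Hausdorff}.  So none of these properties is decidable.
\end{proof}

\begin{corollary}
  \label{cor:nucleus}
  There is no computable function~\(\beta\) such that the nucleus of every
  contracting group generated by an automaton over \(\{0,1\}\) with \(n\)
  states has at most \(\beta(n)\) elements.
\end{corollary}

\begin{proof}
  Suppose that \(\beta\) exists, and let \(G\) be given by an automaton
  with \(n\) states.  For each automaton~\(\Nuc\) over \(\{0,1\}\) with at
  most \(\beta(n)\) states, let \(S\) consist of~\(1\), the states of both
  automata, and their inverses.  Check whether all sufficiently deep
  sections of the elements of \(S\cdot S\) belong to~\(\Nuc\).  This is
  decidable: the sections in question are the states of a finite product
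  automaton that can be reached from a cycle, and it is decidable whether
  two states act in the same way.

  If some~\(\Nuc\) passes the check, then \(S\) generates a contracting
  group by \cite[Lemma~2.11.2]{Nekrashevych:Book}.  Its subgroup~\(G\) is
  closed under sections and hence contracting as well.  Conversely, if
  \(G\) is contracting, then its nucleus is closed under sections and
  passes the check.  So contraction would be decidable, contrary to
  Theorem~\ref{the:main}.
\end{proof}

\section{Simplicity of the groupoid algebras}
\label{sec:simple}

A groupoid that is not Hausdorff may still have simple algebras.  So we
need a different family of automata to treat simplicity.  For a
field~\(\K\), the Nekrashevych algebra \(\K\Gr(G)\) is the span of the
characteristic functions of the basic slices, with the convolution
product.  The reduced \(\Cst\)-algebra \(\Cred(\Gr(G))\) is the completion
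of \(\mathbb C\Gr(G)\) in the regular representations.  Its elements may be
viewed as functions on~\(\Gr(G)\), and its norm dominates the supremum norm.

We use the following result from \cite[Theorems 3.14 and~4.10]{CEPSS}.
Consider a second countable, minimal, effective, ample groupoid with
Hausdorff unit space.  Its algebra over~\(\K\), or its reduced
\(\Cst\)-algebra, is simple provided each nonzero element of that algebra
is nonzero at all points of some nonempty open set.  The next lemma is a
variant of the criterion called condition~(S) in~\cite{CEPSS}.

\begin{lemma}
  \label{lem:simple}
  Let \(G\) be an automaton group over~\(X\).  Assume that for each
  \(\xi\in X\) and any finitely many nontrivial elements of
  \(\{g|_\xi : g\in G\}\), there is a word that is moved by all of them.
  Then \(\K\Gr(G)\) is simple for every field~\(\K\), and \(\Cred(\Gr(G))\)
  is simple.
\end{lemma}

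\begin{proof}
  Let \(f\in\K\Gr(G)\) and \(x\in X^\omega\).  We claim that \(f\) has the
  constant value~\(f(x)\) on some nonempty open set of units.  Write \(f\)
  in terms of finitely many basic slices, and let \(v\) be a sufficiently
  long prefix of~\(x\).  A slice that contains the unit~\(x\) then contains
  \(vX^\omega\).  A slice whose units do not have \(x\) in their closure is
  disjoint from~\(vX^\omega\).  Each remaining slice has the form
  \(\Theta(u,g,u)\) by Lemma~\ref{lem:Hausdorff}.  Its homeomorphism
  fixes~\(x\), but is not the identity near~\(x\).  We may assume that \(v\)
  is longer than~\(u\).  Then this homeomorphism restricts to
  \(vy\mapsto v\,h(y)\), where \(h\) is a nontrivial section at the last
  letter of~\(v\).  By assumption, a word~\(w\) is moved by all these
  elements~\(h\).  Thus each of our slices contains \(vwX^\omega\) if it
  contains~\(x\), and is disjoint from \(vwX^\omega\) otherwise.  This
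  proves the claim.

  Now let \(f\neq0\) belong to one of the algebras, and choose an
  arrow~\(\gamma\) with \(f(\gamma)\neq0\).  We must find a nonempty open set
  on which \(f\) has no zeros.  Convolution with the characteristic function
  of the inverse of a basic slice through~\(\gamma\) reduces this to the case
  where \(\gamma\) is a unit~\(x\).  For \(\K\Gr(G)\), the claim finishes the
  proof.  For \(\Cred(\Gr(G))\), apply the claim to some
  \(f'\in\mathbb C\Gr(G)\) with \(\lVert f-f'\rVert<\abs{f(x)}/2\).
\end{proof}

Let \(V\) be the group of permutations of \(\{1,2,3,4\}\) generated by
\(\kappa_1\defeq(1\,2)\) and \(\kappa_2\defeq(3\,4)\).  The following lemma
adapts Mihailova's construction~\cite{Mihailova}.

\begin{lemma}
  \label{lem:Mihailova}
  Let \(\Pi=\langle S\mid R\rangle\) be a finitely presented group.  From a
  word~\(w\) in its generators, one can compute finitely many generators of a
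  subgroup \(\Gamma_w\subseteq\mathrm{GL}_4(\Z)\times V\) such that
  \(V\subseteq\Gamma_w\) if \(w=1\) in~\(\Pi\), and \(V\cap\Gamma_w=\{1\}\)
  otherwise.
\end{lemma}

\begin{proof}
  Let \(\Phi\) be the free group on \(S\sqcup\{b,c_1,c_2\}\).  Put
  \(y\defeq wbw^{-1}b^{-1}\) and \(\varrho_i\defeq c_iyc_i^{-1}y^{-1}\).  Let
  \(D\) be the normal subgroup of \(\Phi\times V\) generated by \((r,1)\) for
  \(r\in R\) and \((\varrho_i,\kappa_i)\) for \(i=1,2\).

  If \(w=1\) in~\(\Pi\), then \((\varrho_i,1)\in D\) and so \(V\subseteq D\).
  Otherwise, \(y\) has infinite order in the free product
  \(\Pi*\langle b\rangle\).  So there are automorphisms of
  \(\langle y\rangle\times V\) that fix~\(V\) pointwise and map \(y\)
  to~\(\kappa_iy\).  The group \((\Phi\times V)/D\) is the HNN extension of
  \((\Pi*\langle b\rangle)\times V\) along these two automorphisms, with
  stable letters \(c_1,c_2\).  The base group embeds into an HNN extension
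  (see \cite[Chapter~IV]{Lyndon-Schupp}).  Hence \(V\cap D=\{1\}\).

  Let \(\Gamma_w\subseteq\Phi\times\Phi\times V\) be generated by \((s,s,1)\)
  for the free generators~\(s\) of~\(\Phi\), by \((r,1,1)\) for \(r\in R\), and
  by \((\varrho_i,1,\kappa_i)\) for \(i=1,2\).  Since \(V\) is abelian,
  \[
    \Gamma_w=\{(af,f,\kappa) : (a,\kappa)\in D,\ f\in\Phi\}.
  \]
  So \(V\cap\Gamma_w=V\cap D\).  A fixed embedding of~\(\Phi\) into
  \(\mathrm{SL}_2(\Z)\) identifies \(\Phi\times\Phi\) with a group of block
  diagonal matrices in \(\mathrm{GL}_4(\Z)\).
\end{proof}

Let \(Y\defeq\{0,1\}^4\) and identify \(Y^\omega\) with the group~\(\Z_2^4\) of
vectors of \(2\)-adic integers.  The affine group
\(H\defeq\Z^4\rtimes\mathrm{GL}_4(\Z)\) acts on it.  Following
\cite{Brunner-Sidki}, the map \(x\mapsto Bx+a\) sends the letter~\(\eta\) to the
letter \(\eta'\equiv B\eta+a\bmod2\), and its section at~\(\eta\) is
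\[
  x\mapsto Bx+\frac{B\eta+a-\eta'}{2}.
\]
The translation parts stay bounded when this is iterated.  So each element
of~\(H\) has a finite, computable set of sections.  The fixed points of a
nontrivial element of~\(H\) lie in a proper affine subspace and hence form a
closed, nowhere dense set.  Therefore, any finitely many nontrivial elements
of~\(H\) move a common word in~\(Y^*\).

We use the alphabet
\[
  X\defeq Y\sqcup\{\circ,\bullet\}\sqcup\{1,2,3,4\}
\]
with 22 letters.  For \(h\in H\), let \(\hat h\) act on~\(X^\omega\) by applying
\(h\) to the longest prefix with letters in~\(Y\) and leaving the rest unchanged.
For \(\gamma=(h,\kappa)\in H\times V\), define \(\tilde\gamma\) by
\[
  \tilde\gamma(\xi x)\defeq
  \begin{cases}
    \xi\,\tilde\gamma(x) &\text{if }\xi=\circ,\\
    \xi\,\hat h(x) &\text{if }\xi=\bullet,\\
    \kappa(\xi)\,x &\text{if }\xi\in\{1,2,3,4\},\\
    \xi x &\text{if }\xi\in Y.
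  \end{cases}
\]
Both \(h\mapsto\hat h\) and \(\gamma\mapsto\tilde\gamma\) are injective
homomorphisms.  Consider the maps \(\tilde\gamma\) and \(\widehat{h|_v}\) for the
generators \(\gamma=(h,\kappa)\) of~\(\Gamma_w\) and \(v\in Y^*\), together with
the identity map.  They form a finite automaton over~\(X\), which is computable
from~\(w\).  Let \(G_w\) be the group it generates.

\begin{theorem}
  \label{the:simple}
  If \(w\neq1\) in~\(\Pi\), then \(\Cred(\Gr(G_w))\) and the algebras
  \(\K\Gr(G_w)\) for all fields~\(\K\) are simple.  If \(w=1\) in~\(\Pi\), then
  none of them is simple.  Hence, for a group~\(G\) given by a finite automaton
  over an alphabet with 22 letters, the simplicity of \(\Cred(\Gr(G))\) is
  undecidable, and so is the simplicity of \(\K\Gr(G)\) for each field~\(\K\).
\end{theorem}

\begin{proof}
  The maps~\(\hat h\) only move sequences that begin with a letter in~\(Y\), and
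  the maps~\(\tilde\gamma\) only move the other sequences.  So they commute, and
  each element of~\(G_w\) has the form \(\hat h\tilde\gamma\) with \(h\in H\) and
  \(\gamma\in\Gamma_w\).  Its section at~\(\circ\) is~\(\tilde\gamma\), and its
  sections at all other letters belong to~\(\hat H\).

  Let \(w\neq1\).  We check the assumption of Lemma~\ref{lem:simple}.  Finitely
  many nontrivial elements of~\(\hat H\) move a common word in~\(Y^*\).  A
  nontrivial element of~\(\Gamma_w\) has a nontrivial component in~\(H\) by
  Lemma~\ref{lem:Mihailova}.  So for finitely many nontrivial
  \(\gamma\in\Gamma_w\), the maps~\(\tilde\gamma\) move a common word
  \(\bullet v\) with \(v\in Y^*\).  Thus all the algebras are simple.

  Let \(w=1\).  Then \(\tilde\kappa_1,\tilde\kappa_2\in G_w\).  Write \(\chi(g)\)
  for the characteristic function of the set of all germs of \(g\in G_w\), and
  put
  \[
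    f\defeq\chi(1)-\chi(\tilde\kappa_1)-\chi(\tilde\kappa_2)
    +\chi(\tilde\kappa_1\tilde\kappa_2).
  \]
  The four group elements have different germs at~\(\circ^\omega\).  So
  \(f\neq0\) over any field.  Near any other point~\(x\), at least one of
  \(\tilde\kappa_1\) and~\(\tilde\kappa_2\) is the identity, because \(\kappa_1\)
  and~\(\kappa_2\) cannot both move the first letter of~\(x\) that differs
  from~\(\circ\).  The four germs at~\(x\) then cancel in pairs.  So \(f\) vanishes
  on all arrows whose source is not~\(\circ^\omega\).

  The orbit of~\(\circ^\omega\) is countable.  Choose a point~\(x\) outside it.
  The regular representation on the arrows with source~\(x\) is unital and
  annihilates~\(f\).  So its kernel is a nonzero proper ideal, both in
  \(\K\Gr(G_w)\) and in \(\Cred(\Gr(G_w))\).

  The last statement follows by choosing for~\(\Pi\) a finitely presented group
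  with undecidable word problem (see \cite[Chapter~IV]{Lyndon-Schupp}).
\end{proof}

\end{document}
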